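# Derivation of Discrete Velocity Boltzmann Equations from Hard Core Dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Broadwell equations, and a class of discrete velocity models with binary and higher order collisions, from the deterministic Hamiltonian dynamics of identical particles with hard cores. The derivation holds for as long as the kinetic solution stays bounded. Uchiyama showed in 1988 that the natural candidate, a gas of hard squares with four velocities, does not converge to the Broadwell equation. We show that the shape of the core is responsible. For planar cores made of squares, short time convergence holds if and only if the normalized additive energy of the shadows of the core tends to zero.

## 1. Introduction

The plane Broadwell equation describes a gas whose particles have the four velocities $\pm e_1,\pm e_2$. With $a^\perp$ the rotation of $a$ by a right angle, the densities $f_a(t,x)$ solve

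$$\partial_tf_a+a\cdot\nabla_xf_a=f_{a^\perp}f_{-a^\perp}-f_af_{-a}.\tag{1.1}$$

It is the simplest of the discrete velocity models of Broadwell [3, 4] and Gatignol [14]. This paper asks whether such equations are limits of mechanical systems.

For the Boltzmann equation this is known. Lanford [16] derived it from hard spheres for short times, and Deng, Hani and Ma [9] reached the whole lifespan of a regular solution. Deng, Jiang and Wu [10] treated short range potentials. Ampatzoglou, Pavlović and Warner [1] derived an equation with collisions of higher order. All of these results concern continuously distributed velocities.

For discrete velocities the known results on deterministic dynamics are negative. Hard squares with diagonals parallel to the axes keep their velocities in $\{\pm e_1,\pm e_2\}$ and formally lead to (1.1). Uchiyama [22] proved that their Boltzmann–Grad limit does not solve (1.1); see also [8, 20]. De Masi, Esposito and Presutti [11] found the same failure for the deterministic HPP lattice gas. The existing derivations, such as [6, 11, 21], put randomness into the dynamics. As far as we know, no Hamiltonian derivation of (1.1) has been given, even for short times. We give one here.

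### 1.1. Discrete velocity models

Let $d\ge2$, let $V\subset\mathbb R^d$ be finite, and let $2\le k\le K$. Put

$$E_k=\Big\{x\in(\mathbb R^d)^k:\ \sum_i x_i=0\Big\},$$

and let $\pi$ be the orthogonal projection onto $E_k$. We call $\pi x$ and $\pi v$ the relative position and the relative velocity of $k$ particles.

A model is given by rates $A(v,v')\ge0$ for $v,v'\in V^k$. The pair $(v,v')$ is a *collision* if its rate is positive. If $n_a(v)$ counts the components of $v$ equal to $a$, the kinetic equation is

$$\partial_tf_a+a\cdot\nabla_xf_a=\sum_{k=2}^K\frac1{k!}\sum_{v,v'\in V^k}A(v,v')\big(n_a(v')-n_a(v)\big)\prod_{i=1}^kf_{v_i}.\tag{1.2}$$

We make three assumptions.

* **(H1)** $A$ is symmetric and invariant under relabelling of the particles. Every collision conserves momentum and energy, and $\pi v,\pi v'$ are linearly independent.
* **(H2)** Let $(v,v')$ be a collision, $\lambda\ne0$ and $\xi\in\mathbb R^d$. If $w=(\lambda v_i+\xi)_i$ lies in $V^k$, then so does $w'=(\lambda v_i'+\xi)_i$, and $A(w,w')=|\lambda|A(v,v')$.
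* **(H3)** Suppose that the velocities $v_I$ of a set $I$ of particles admit a collision, and that a different set $J$ undergoes a collision. Then the new relative velocity of $I$ either equals $\pi v_I$ or is not a multiple of it.

Assumption (H2) expresses the invariance of hard core motion under Galilean transformations and rescalings of time. Assumption (H3) prevents a group of particles from retracing its relative path. The following models satisfy all three.

1. *The Broadwell model in any dimension.* Here $V=\{\pm e_i\}$, and $(a,-a)\to(b,-b)$ has rate $1/2$ for $b\perp a$. For $d=2$ this is (1.1). Only opposite velocities differ by a multiple of a coordinate vector, which gives (H2) and (H3).
2. *The eight velocity model.* Here $V=\{\pm1\}^3$. Two velocities that differ in at least two coordinates exchange one of these coordinates, at a rate proportional to their distance. Another collision changes only one coordinate of their difference, which gives (H3).
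3. *The triple collisions of the hexagonal model.* Here $V$ is a regular hexagon centred at $0$, and an equilateral triple turns by $\pm60^\circ$ at a fixed rate. The only homothetic copies of such a triple $v$ in $V^3$ are $\pm v$, which gives (H2). Another collision leaves one member unchanged and cannot make the three velocities equal, which gives (H3).

### 1.2. Challenges in the derivation

1. *Recollisions are not rare.* Take two particles moving right and two moving left. If three of the four opposing pairs of hard squares are on a collision course, then so is the fourth, with probability $2/3$. In the variables of the problem, the set $S$ of impact parameters that produce a collision is an interval, and $b_1+b_2+b_3\in S$ for many $b_i\in S$. A suitable core must destroy this additive structure.

2. *The velocities must stay in $V$.* A wall that produces one collision of the model can also be hit by other velocities, which it generally reflects out of $V$. The walls must be nearly invisible from those directions.

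### 1.3. Roadmap and main results in brief

**Informal statement of the results.** Under (H1)–(H3) there are hard cores, depending only on the model and on the number $N$ of particles, whose dynamics converges to (1.2) on the whole lifespan of a bounded solution. In the plane, a gas with a core made of squares converges to (1.1) for short times exactly when the probability of $b_1+b_2+b_3\in S$ tends to zero.

For the first result we arrange flat mirrors in $E_k$ into blinds, each visible from only two directions. This is the Venetian blind construction of geometric measure theory [12]; for invisibility in billiards see [5, 17, 18]. We scatter the blinds at random and then fix them. The relative position of each group of particles then moves in a Lorentz gas, and Gallavotti's argument [13] compares the dynamics with a jump process similar to Cercignani's soft spheres [7]. For the second result we identify the recollisions that survive in Lanford's expansion.

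The cores are not convex and they vary with $N$. In the first result they are not explicit, their diameter tends to zero slowly, and we obtain no rate. We do not treat models that violate (H3). The second result is limited to short times, but it covers explicit rigid molecules.

**Organization of the paper.** Section 2 defines the dynamics and Section 3 states the theorems. Sections 4–6 prove the first theorem, and Sections 7–9 prove the second.

## 2. Finite dynamics

### 2.1. Hard cores of higher order

A *hard core* of order $k$ is a permutation invariant set $O_k\subset E_k$ that is a finite union of bounded open polytopes. A configuration of $N$ particles is *admissible* if $\pi x_I\notin O_k$ for every $k$ and every $k$-tuple $I$ of distinct particles. The dynamics is the billiard flow in the set of admissible configurations.

Thus the particles move freely until some $\pi x_I$ reaches $\partial O_k$. Then $\pi v_I$ is reflected specularly, while the mean velocity of $I$ and all other velocities are unchanged. This flow is Hamiltonian and reversible, and it conserves momentum and energy. The description of $k$-body collisions by such reflections, with cross-sections of order $N^{1-k}$, is that of [1], where $O_k$ is a ball.

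A trajectory is *regular* on $[0,T]$ if it has finitely many collisions, each involves one set $I$ and a smooth point of the boundary, and all velocities stay in $V$.

Let $f_0$ be a probability density on $\mathbb R^d\times V$. The initial law is $f_0^{\otimes N}$ conditioned on admissibility, and there is no other randomness. We write $\mu_N(t)=N^{-1}\sum_i\delta_{(x_i(t),v_i(t))}$ and

$$\operatorname{dist}(\mu,\mu')=\sup\Big\{\int\varphi\,d(\mu-\mu'):\ |\varphi|\le1,\ \operatorname{Lip}_x\varphi\le1\Big\}.$$

### 2.2. Planar cores made of squares

Let $V=\{\pm e_1,\pm e_2\}$ and $\Diamond=\{y\in\mathbb R^2:|y_1|+|y_2|<1\}$. Let $P=-P\subset\mathbb R^2$ be a set of $q$ points. We impose the pair constraint

$$x_i-x_j\notin O:=P+\varepsilon\Diamond .$$

The set $P$ and the size $\varepsilon$ depend on $N$. We assume

$$4Nq\varepsilon=1,\qquad \delta:=\varepsilon+\max_{p\in P}|p|\to0,\tag{2.1}$$

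and that the squares do not screen each other:

$$|\ell(p-p')|>2\varepsilon\quad\text{for }p\ne p'\text{ in }P\text{ and }\ell(y)\in\{y_1,\ y_2,\ y_1+y_2,\ y_1-y_2\}.\tag{2.2}$$

Uchiyama's system is the case $P=\{0\}$.

In a *head-on* collision two opposite velocities turn by a right angle. In a *perpendicular* collision two velocities are exchanged. By (2.2), a line parallel to an axis or a diagonal meets at most one square. Hence an isolated pair collides at most once.

The flow is defined almost everywhere and preserves the product of Lebesgue and counting measure, by the usual argument [8]. Indeed, in a bounded region the states with two contacts within a time $h$ have measure $O(h^2)$, and the states that first hit a corner form a null set.

The *shadows* of $O$ are its projections $S_1,S_2$ on the two axes. They are symmetric sets. With $b_1,b_2,b_3$ independent and uniform on $S_j$, define the normalized additive energies

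$$\mathcal E_{j,N}=\mathbb P(b_1+b_2+b_3\in S_j)=\frac{\|1_{S_j}*1_{S_j}\|_2^2}{|S_j|^3},\qquad\mathcal E_N=\max_{j=1,2}\mathcal E_{j,N}.$$

By the Cauchy–Schwarz inequality,

$$\sup_{c\in\mathbb R}\mathbb P(b_1+b_2+c\in S_j)\le|S_j|^{-3/2}\|1_{S_j}*1_{S_j}\|_2\le\mathcal E_N^{1/2}.\tag{2.3}$$

## 3. Statement of the main results

**Theorem 3.1.** *Assume (H1)–(H3). There are hard cores $O_{k,N}$, $2\le k\le K$, which depend only on the model and on $N$ and shrink to the origin, with the following property. Let $f_0$ be a Lipschitz, compactly supported probability density. Suppose that (1.2) has a bounded mild solution $f$ on $[0,T]$ with datum $f_0$. Then, as $N\to\infty$, the trajectory is regular on $[0,T]$ with probability tending to one, and*

$$\sup_{t\le T}\operatorname{dist}\big(\mu_N(t),f(t)\big)\to0\quad\text{in probability.}$$

By exchangeability, the $s$-particle marginals converge weakly to $f(t)^{\otimes s}$.

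**Theorem 3.2.** *Consider the planar gas under (2.1)–(2.2), and let $F_N^{(s)}(t)$ be its marginals. Let $f_0$ be a continuous, compactly supported probability density, and let $f$ solve (1.1).*

*(i) For $t\le T_0:=(32\|f_0\|_\infty)^{-1}$ and every $s$,*

$$\limsup_N\|F_N^{(s)}(t)-f(t)^{\otimes s}\|_{L^1}\le C_{s,f_0}\limsup_N\mathcal E_N^{1/2}.$$

*(ii) Suppose that $f_{0,e_1}=f_{0,-e_1}$ and $f_{0,\pm e_2}=0$. There are $c,C>0$, depending only on $f_0$, such that for each sufficiently small $t$,*

$$\int\big(F_N^{(1)}(t,x,e_1)-f_{e_1}(t,x)\big)\,dx\ \ge\ c\,\mathcal E_{2,N}\,t^3-Ct^4-o(1)\qquad(N\to\infty).$$

*The same holds with the axes interchanged.*

*Consequently the gas converges to (1.1) for short times, for all such data $f_0$, if and only if $\mathcal E_N\to0$.*

**Corollary 3.3.** *Convergence fails if $q$ stays bounded. It holds for the rigid, non-rotating molecule made of the $m$ squares*

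$$5^{j+1}\varepsilon\,(1,2)+\tfrac\varepsilon2\Diamond,\qquad 1\le j\le m,$$

*whenever $m\to\infty$ and $5^m=o(N)$.*

## 4. The jump process

Fix $\delta>0$. Let $\chi_k\ge0$ be a smooth radial function on $E_k$, supported in the ball of radius $\delta$, with $\int\chi_k(\pi(0,y))\,dy=1$. The integral is over $y\in(\mathbb R^d)^{k-1}$.

In the *jump process* the particles move freely, and each set $I$ of $k$ particles changes its velocities from $v_I$ to $v'$ at the rate

$$N^{1-k}A(v_I,v')\chi_k(\pi x_I).\tag{4.1}$$

Its mean field equation is

$$\frac d{dt}\langle\mu,\varphi\rangle=\langle\mu,v\cdot\nabla_x\varphi\rangle+\sum_k\frac1{k!}\int\chi_k(\pi x)\sum_{v'}A(v,v')\sum_{i=1}^k\big(\varphi(x_i,v_i')-\varphi(x_i,v_i)\big)\,d\mu^{\otimes k}.\tag{4.2}$$

Let $\mathcal F_j$ be the set of probability densities that are $j$-Lipschitz in $x$ and supported in $|x|\le j$. It is compact in $L^1$. The following facts are standard, cf. [15].

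**Proposition 4.1.**

*(i) For each compactly supported $f_0$, equation (4.2) has a unique solution $f^\delta$. On bounded time intervals it is a Lipschitz function of $f_0$ in total variation.*

*(ii) For the jump process started from $f_0^{\otimes N}$, we have $\mathbb E\sup_{t\le T}\operatorname{dist}(\mu_N(t),f^\delta(t))\to0$ as $N\to\infty$, uniformly for $f_0\in\mathcal F_j$.*

*(iii) If $f_0,f,T$ are as in Theorem 3.1, then $\sup_{t\le T}\operatorname{dist}(f^\delta(t),f(t))\to0$ as $\delta\to0$.*

*Proof.* The collision term $Q^\delta$ of (4.2) is a sum of bounded multilinear maps on finite measures. Duhamel's formula and Gronwall's lemma give uniqueness among solutions of bounded total variation, and the Lipschitz bound.

For smooth $\varphi$, the empirical measure satisfies the integrated form of (4.2) up to two errors. One is a martingale with bracket $O(1/N)$. The other, of size $O(1/N)$, comes from repeated indices. The drifts are bounded, the jumps are $O(1/N)$, and the supports lie in a fixed compact set. So the laws are tight, and every limit is a continuous solution of (4.2). This proves existence and convergence. The argument also applies to data $f_0^N\to f_0$ in $L^1$, so compactness of $\mathcal F_j$ gives the uniformity in (ii).

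For (iii), Picard iteration and uniqueness show that $f$ is continuous with compact support. The maps $Q^\delta$ are Lipschitz on bounded sets of $L^\infty$, uniformly in $\delta$. Moreover $Q^\delta(f)$ converges uniformly to the right side of (1.2). By Gronwall's lemma, for small $\delta$ the solution $f^\delta$ is bounded on $[0,T]$, and it converges uniformly to $f$. The supports stay in a common compact set. ∎

## 5. Geometric estimates

### 5.1. Blinds

Fix $k$, and let $n_k=\dim E_k\ge2$. Let $\mathcal D$ be the finite set of lines spanned by the nonzero vectors $\pi v$, $v\in V^k$.

For a collision $(v,v')$ we have $|\pi v|=|\pi v'|$. So the reflection $R$ of $E_k$ with normal $\pi v-\pi v'$ interchanges $\pi v$ and $\pi v'$. It also interchanges the distinct lines $D,D'$ that they span. We call $\alpha=(\{D,D'\},R)$ the *type* of the collision, and we extend $R$ by the identity on $E_k^\perp$.

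By (H1) and (H2) there is a constant $c_\alpha>0$ such that

$$w\in V^k,\quad0\ne\pi w\in D\cup D'\quad\Longrightarrow\quad Rw\in V^k,\quad A(w,Rw)=c_\alpha|\pi w|.\tag{5.1}$$

Thus the collisions starting from $w$ correspond one to one to the types having $\mathbb R\pi w$ as one of their lines. Permutations act on types and preserve $c_\alpha$.

The *shadow* of a set along a line is its projection on the orthogonal hyperplane. A *plate* of type $\alpha$ is a closed $(n_k-1)$-dimensional cube parallel to the hyperplane fixed by $R$.

**Lemma 5.1.** *For every type $\alpha$ and every $\gamma>0$ there is a finite union $B_\alpha$ of plates such that:*

*(i) every line parallel to $D$ or $D'$ meets $B_\alpha$ in at most one point;*

*(ii) the shadows of $B_\alpha$ along $D$ and $D'$ have the same measure $\beta_\alpha>0$;*

*(iii) its shadow along any other line of $\mathcal D$ has measure at most $\gamma\beta_\alpha$.*

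*Proof.* Let $u_1,\dots,u_L$ span the other lines of $\mathcal D$. For an integer $M$ and $h\in\mathbb R^L$, consider the $M^L$ points

$$\sum_{l=1}^Lj_lh_lu_l,\qquad j\in\{1,\dots,M\}^L.$$

No $u_l$ lies in $D$ or $D'$. So for $h$ outside finitely many proper subspaces, these points have distinct projections along $D$ and along $D'$. Fix such an $h$, and centre a copy of one small plate at each point.

The lines $D,D'$ are transversal to the plates, so (i) holds if the plate is small enough. Since $R$ interchanges the two lines, they make the same angle with the plates. This gives (ii), with $\beta_\alpha=\kappa M^L\cdot(\text{area of a plate})$, where $\kappa>0$ depends only on $\alpha$.

Along $u_l$, plates that differ only in the index $j_l$ have the same shadow. So the shadow of $B_\alpha$ has measure at most $\beta_\alpha/(\kappa M)$. Take $M$ large. ∎

We call $B_\alpha$ a *blind*.

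### 5.2. Absence of returns

A *history* of the jump process consists of the initial state, the jump times $0<t_1<\dots<t_n<T$, the sets $I_j$ that jump, and the new velocities. We order each $I_j$ increasingly. Histories carry Lebesgue measure in the positions and times, and counting measure in the other data.

**Lemma 5.2.** *Almost every history has the following property. If $I$ is an ordered tuple of $|I_j|$ distinct particles, $t\in[0,T]$, and $\pi x_I(t)=\pi x_{I_j}(t_j)$, then $I=I_j$ as ordered tuples and $t=t_j$.*

*Proof.* Fix the discrete data and the closed interval between consecutive jumps that contains $t$. There are countably many such choices.

*Case 1: $I\ne I_j$.* Let $t_*$ be the left endpoint of the interval, and let $u$ be the relative velocity of $I$ on it. The equality forces

$$\pi x_I(t_*)-\pi x_{I_j}(t_j)\in\mathbb Ru.$$

Choose a slot in which the two tuples differ. Translate by $\xi$ the initial position of the particle that occupies this slot in $I$. Then $x_I(t_*)-x_{I_j}(t_j)$ changes by $\xi$ in that slot, and by $0$ or $-\xi$ in each other slot. So the left side is an affine function of the initial positions, of rank at least $d\ge2$. The condition defines a null set.

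*Case 2: $I=I_j$ and $t>t_j$.* Let $u_0,\dots,u_p$ be the relative velocities of $I$ on the successive intervals from $t_j$ to $t$. Let $s_0,\dots,s_{p-1}$ be the lengths of the complete intervals. A return forces $\sum_{l<p}s_lu_l\in\mathbb Ru_p$.

The $s_l$ are independent coordinates. So this is a null set unless every $u_l$ is a multiple of $u_p$. Since $u_0\ne0$, every $u_l$ is then a multiple of $u_0$.

In that case we claim that $u_l=u_0$ for all $l$. Suppose that $u_l=u_0$. By (H1) and (H2), the velocities of $I$ admit a collision. The next jump is not a jump of $I$, because by (H1) that would make $u_{l+1}$ independent of $u_0$. So (H3) applies and gives $u_{l+1}=u_0$.

The displacement is therefore $(t-t_j)u_0\ne0$, and there is no return. The case $t<t_j$ is the same, because $A$ is symmetric. ∎

## 6. Proof of Theorem 3.1

Fix $N,\delta,T,\gamma$, the blinds of Lemma 5.1, and a scale $r>0$. Let $\Pi$ be a Poisson process of pairs $(z,\alpha)$, where $\alpha$ is a type of some order $k$ and $z\in E_k$, with intensity

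$$\rho_\alpha(z)\,dz=\frac{N^{1-k}c_\alpha\chi_k(z)}{k!\,r^{n_k-1}\beta_\alpha}\,dz.\tag{6.1}$$

For each point of $\Pi$, place in $E_k$ the blind $z+rB_\alpha$ and all its images under permutations.

For the moment the plates are two-sided mirrors of zero thickness. A trajectory is regular if it has finitely many reflections, each involves one set of particles and an interior point of one plate, it touches no plate otherwise, and its velocities stay in $V$. We assign one extra history $\dagger$ to all other trajectories.

**Proposition 6.1.** *Run two systems of $N$ particles among the same mirrors, from independent initial states of law $f_0^{\otimes N}$. Let $\mathbb Q_r$ be the joint law of their histories, averaged over $\Pi$. Let $\mathbb Q$ be the law of two independent jump processes. Then*

$$\limsup_{r\to0}\|\mathbb Q_r-\mathbb Q\|_{TV}\le C\gamma,$$

*where $C$ depends only on the model and on $N,\delta,T$.*

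*Proof.* Regard the two systems as one system of $2N$ particles, in which only tuples within the same half interact. Lemma 5.2 applies to it unchanged.

The density of $\mathbb Q$ at a history $\mathsf h$ is

$$p(\mathsf h)=f_0^{\otimes2N}\,e^{-\Lambda(\mathsf h)}\prod_{j=1}^n\lambda_j .$$

Here $\lambda_j$ is the rate (4.1) of the $j$-th jump, and $\Lambda$ is the time integral of the total jump rate. The rates are bounded, so $p$ has total mass one.

We bound $\mathbb Q_r$ from below by counting only trajectories whose reflections come from distinct points $(z_j,\alpha_j)$ of $\Pi$. By the Mecke formula, we must integrate over these points with the intensities (6.1). We then multiply by the probability $e^{-\Lambda_r(\mathsf h)}$ that no blind of an independent copy of $\Pi$ touches the trajectory.

*The reflections.* Consider the $j$-th jump, of order $k$. For each of the $k!$ orderings $I$ of $I_j$, exactly one type $\alpha_j$ produces it. Let $u$ be the incoming relative velocity of $I$, let $\nu$ be the unit normal to the plates, and let $y_j\in rB_{\alpha_j}$ be the point of impact. Then

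$$z_j=\pi x_I(t_j)-y_j.$$

The change of variables $(t_j,y_j)_j\mapsto(z_j)_j$ is triangular, and its $j$-th Jacobian factor is $|u\cdot\nu|$. It is injective on the parameters that describe actual trajectories, because the blinds determine the trajectory.

Let $\mathsf h$ have the property of Lemma 5.2. For small $r$, every choice of interior points $y_j$ describes an actual trajectory among these $n$ blinds and their images. Indeed, the ordered tuple $I$ approaches the $j$-th blind only near time $t_j$, and no other ordered tuple approaches it. Near $t_j$, the tuple $I$ arrives and leaves along the two lines of the type. By Lemma 5.1(i), it meets the blind exactly once.

We have $\int_{rB_\alpha}|u\cdot\nu|\,dS=|u|r^{n_k-1}\beta_\alpha$. We integrate over $y_j$ and sum over the $k!$ orderings. By (5.1) and (6.1), the result tends to $\lambda_j$ as $r\to0$.

*The other blinds.* We bound $\Lambda_r$ by summing over all ordered tuples, all straight segments of their relative paths, and all types.

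If a segment is parallel to one of the two lines of $\alpha$, we use the change of variables above. The sum of these contributions has upper limit at most $\Lambda(\mathsf h)$.

If a segment has another direction and length $l$, the centres of the blinds that meet it fill a volume at most

$$(l+r\operatorname{diam}B_\alpha)\,\gamma\,r^{n_k-1}\beta_\alpha,$$

by Lemma 5.1(iii). A segment of zero velocity contributes nothing. Hence $\limsup_{r\to0}\Lambda_r\le\Lambda+C\gamma$.

So $\mathbb Q_r$ dominates a measure with density $p_r$, where $\liminf_r p_r\ge e^{-C\gamma}p$ almost everywhere. Fatou's lemma gives $\liminf_r\int\min(p_r,p)\ge e^{-C\gamma}$, and the claim follows. ∎

*Proof of Theorem 3.1.* For an integer $j$ take $\delta=1/j$. For $f_0\in\mathcal F_j$ put

$$G_{f_0}=\sup_{t\le j}\operatorname{dist}\big(\mu_N(t),f^{\delta}(t)\big),$$

and put $G_{f_0}=2$ on trajectories that are not regular on $[0,j]$. By Proposition 4.1 there is an increasing sequence $N_j$ such that the jump process satisfies $\mathbb EG_{f_0}\le1/j$ for all $N\ge N_j$ and $f_0\in\mathcal F_j$.

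Fix $N$ with $N_j\le N<N_{j+1}$. We have $\|f_0^{\otimes N}-g_0^{\otimes N}\|_1\le N\|f_0-g_0\|_1$. With Proposition 4.1(i), this shows that $\mathbb EG_{f_0}$ is Lipschitz in $f_0$, with a constant independent of the mirrors. So there is a finite set $\mathcal N\subset\mathcal F_j$ that determines its supremum over $\mathcal F_j$ up to $1/j$.

For $f_0\in\mathcal N$ let $X=\mathbb E[G_{f_0}\mid\Pi]$. Proposition 6.1 controls both $\mathbb EX$ and $\mathbb EX^2$. Taking $\gamma$ and then $r$ small, we make $X$ as close as we wish in $L^2$ to the expectation of $G_{f_0}$ under the jump process. By Chebyshev's inequality, some realization of $\Pi$ has $X\le2/j$ for every $f_0\in\mathcal N$. We may also assume that all blinds lie in the ball of radius $2/j$. Fix this realization.

Now give each plate a thickness $\theta>0$, and let $O_{k,N}$ be the union of the resulting open boxes in $E_k$. A regular trajectory has finitely many transversal reflections at interior points of plates. It therefore persists for small $\theta$, with the same sequence of velocities and with positions and collision times changed by $o(1)$. At any time at most $K$ velocities differ, so $G_{f_0}$ changes by at most $2K/N+o(1)$. The probability of admissibility tends to one as $\theta\to0$, uniformly on $\mathcal F_j$.

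For small $\theta$ we conclude that the hard core dynamics satisfies

$$\sup_{f_0\in\mathcal F_j}\mathbb EG_{f_0}\le\frac4j+\frac{2K}N .$$

Any $f_0$ and $T$ as in the theorem satisfy $f_0\in\mathcal F_j$ and $T\le j$ for large $j$. Proposition 4.1(iii) completes the proof. ∎

## 7. Series expansion for the planar gas

From now on we use the setting of Section 2.2.

**Lemma 7.1.** *For large $N$ and all $s\le N$, we have $F_N^{(s)}(0)\le2^sf_0^{\otimes s}$. For fixed $s$, we have $F_N^{(s)}(0)=(1+o(1))f_0^{\otimes s}$ uniformly on admissible states.*

*Proof.* Let $\eta=4N|O|\,\|f_0\|_\infty=2\varepsilon\|f_0\|_\infty$, which tends to zero. Let $\mathcal Z_n$ be the probability that $n$ independent particles are admissible. Then $(1-\eta)\mathcal Z_n\le\mathcal Z_{n+1}\le\mathcal Z_n$ for $n<N$, and so $F_N^{(s)}(0)\le(1-\eta)^{-s}f_0^{\otimes s}$.

In a system of $N-s$ particles, a union bound shows that $s$ given translates of $O$ are empty with probability at least $1-s\eta/(1-\eta)$. This gives the lower bound. ∎

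A *pseudo-trajectory* starts from a state $Z_s$ at time $t$ and follows the flow backwards. At each of the times $t-\sigma_1>\dots>t-\sigma_n>0$, we choose an existing particle $(x_i,v_i)$ and adjoin a particle $(x_i+y,w)$ with $y\in\partial O$. The new state must be admissible. The adjunction has the signed weight

$$N\,(w-v_i)\cdot\nu(y)\,dS(y),\tag{7.1}$$

where $\nu$ is the outer normal. If the weight is positive, the pair is reflected at once and we speak of a *gain*. Otherwise we speak of a *loss*. Let $Z(0)$ be the state reached at time $0$.

**Lemma 7.2.** *We have*

$$F_N^{(s)}(t,Z_s)=\sum_{n=0}^{N-s}\frac{(N-s)!}{(N-s-n)!\,N^n}\int F_N^{(s+n)}(0,Z(0)),\tag{7.2}$$

*where the integral is over the times and the $n$ adjunctions, with the weights (7.1).*

*Proof.* This is Lanford's expansion. We give a pathwise proof, in the spirit of [19], that applies to our cores.

Consider a functional $H$ of an $s$-particle path. We assume that it is a function of the state at time $t$, plus a sum over the collisions among these particles of a function of the time and state of the collision. Let $\hat H(\tau,Z)$ be its value on the isolated trajectory on $[\tau,t]$ that starts from $Z$.

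Follow an $s$-tuple $I$ in the $N$-particle system. The sum accumulated before time $\tau$, plus $\hat H(\tau,Z_I(\tau))$, is constant except when $I$ collides with an outside particle. Therefore

$$\sum_{|I|=s}H(I)=\sum_{|I|=s}\hat H(0,Z_I(0))+\sum_{|I|=s+1}H'(I).$$

Here the sums are over ordered tuples. The functional $H'$ adds up the jumps $\hat H(\tau,Z^+)-\hat H(\tau,Z^-)$ of the first $s$ particles at their collisions with the last one. It has the same form as $H$. Starting from a bounded test function of the final state, we iterate until all $N$ particles are used, and take expectations.

The invariance of the measure gives the flux identity

$$\int g(Z)\sum_{\text{collisions}}\psi(\tau_c,Z_c)\,dZ=\int d\tau\int_{\text{contact}}\psi(\tau,Z)\,g(\Psi_{-\tau}Z)\,d(\text{flux}),$$

where $\Psi$ is the isolated flow. Applied $n$ times, it turns the $n$-th term into the $n$-th term of (7.2). The same identity shows that all the auxiliary trajectories are defined almost everywhere. With absolute values, it shows that all terms are integrable. ∎

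**A naming convention.** Whenever two perpendicular velocities are exchanged, we also exchange the names of the two particles. Each name then keeps its velocity, and its position jumps by at most $\delta$. This does not change (7.2), because each adjunction is summed over all existing particles and the marginals are symmetric.

By (2.1), the adjunctions to a given particle are of the following kinds:

* one head-on loss, of mass $1$, in which the transverse coordinate of $y$ is uniform on the corresponding shadow;
* two head-on gains, one for each direction of turning, each of mass $1/2$;
* two perpendicular gains and two perpendicular losses, each of mass $1/2$.

A *diagram* specifies the velocities in $Z_s$ and, for each adjunction, its kind and the particle concerned. Given the diagram, the normalized weights make the impact points $y$ independent random variables, up to the first head-on recollision.

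The total mass per particle is $4$. So the $n$-th term of (7.2) is bounded by

$$\binom{s+n-1}n(4t)^n(2\|f_0\|_\infty)^{s+n}\le(4\|f_0\|_\infty)^s(16t\|f_0\|_\infty)^n.\tag{7.3}$$

It is supported in a compact set of $Z_s$ independent of $n$ and $N$. For $t\le T_0$ the series converges geometrically.

The *limit series* is obtained by setting $y=0$, ignoring recollisions, and using the data $f_0^{\otimes(s+n)}$ with prefactor one. Its perpendicular gains and losses cancel. What remains is the iterated Duhamel formula for the tensor powers of the solution of (1.1). Since $\|f(t)\|_\infty\le2\|f_0\|_\infty$ on $[0,T_0]$, the remainder tends to zero. Hence the limit series equals $f(t)^{\otimes s}$.

## 8. Elimination of recollisions

Fix a diagram, and use the backward time $\sigma\in[0,t]$. The limit pseudo-trajectory consists of straight pieces, which we call *rays*. A ray $\mathsf r$ has position $X_{\mathsf r}(\sigma)$ and backward velocity $v_{\mathsf r}$.

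Each of the $s$ initial particles starts a ray. At a head-on gain the parent ray ends, and two opposite rays begin, perpendicular to it. At any other adjunction the parent continues and one new ray begins.

Form a graph on the rays by joining each new ray to its parent. At a head-on gain, also join the two new rays by a *sibling edge*. An edge created by a head-on loss is a *loss edge*. Thus two adjacent rays are either perpendicular, or opposite and joined by a sibling edge or a loss edge.

The components of this graph are trees of edges and triangles. So shortest paths are unique, and they use each adjunction at most once. Once a shortest path has entered a ray through the adjunction that created it, it can only pass from parents to children. Hence it contains at most one sibling edge.

A *meeting* is a coincidence $X_{\mathsf r}(\sigma)=X_{\mathsf r'}(\sigma)$ of two non-adjacent rays that both exist at time $\sigma$. Adjacent rays coincide only at their common adjunction.

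**Lemma 8.1.** *For almost every choice of the initial positions and of $\sigma_1,\dots,\sigma_n$, the following hold.*

*(i) Two rays that meet lie in the same component and have different velocities. The shortest path between them alternates between these two velocities.*

*(ii) No meeting occurs at one of the times $0,\sigma_1,\dots,\sigma_n,t$.*

*(iii) If two opposite rays meet, the path between them contains at least two loss edges.*

*Proof.* For rays in different components, a meeting is a nontrivial linear condition on the initial positions.

Otherwise, let $\mathsf r=\mathsf r_0,\dots,\mathsf r_l=\mathsf r'$ be the shortest path. Its edges come from distinct adjunctions $j_1,\dots,j_l$. Adding the differences of consecutive rays gives

$$X_{\mathsf r}(\sigma)-X_{\mathsf r'}(\sigma)=\sigma(v_{\mathsf r}-v_{\mathsf r'})-\sum_{i=1}^l\sigma_{j_i}(v_{\mathsf r_{i-1}}-v_{\mathsf r_i}).$$

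Outside a null set of times, this can vanish only if every increment $v_{\mathsf r_{i-1}}-v_{\mathsf r_i}$ is a multiple of $v_{\mathsf r}-v_{\mathsf r'}$. The increments are nonzero, and a line contains at most two points of $V$. This proves (i).

In particular $l$ is odd, so $l\ge3$, and the meeting time is

$$\sigma_{j_1}-\sigma_{j_2}+\dots+\sigma_{j_l}.\tag{8.1}$$

This proves (ii). For opposite rays, all $l\ge3$ edges are loss edges or sibling edges, and at most one is a sibling edge. This proves (iii). ∎

Removing the loss edges splits the graph into *clusters*. By Lemma 8.1, meetings within a cluster are perpendicular, and meetings between different clusters are head-on.

No three rays take part in one meeting. Three distinct velocities would include an opposite pair, and both rays of that pair would lie in the cluster of the third.

Perpendicular recollisions need not be rare, whatever the core. We therefore keep them. The *decoupled* pseudo-trajectory is defined like the true one, except that particles in different clusters ignore each other.

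**Proposition 8.2.** *Fix parameters as in Lemma 8.1. For large $N$ and almost all impact points, the decoupled pseudo-trajectory has the same velocities as the rays and stays within $C_{n,s}\delta$ of them. It differs from the true pseudo-trajectory with probability at most $(s+2n)^2\mathcal E_N^{1/2}$.*

*Proof.* We argue by induction over the finitely many adjunctions and meetings. Away from them, the rays are at a positive distance from each other.

At an adjunction no third ray is present. So the adjunction is admissible, and by (2.2) the pair separates without further contact. At a meeting within a cluster the two particles collide at most once. By the naming convention, this preserves their velocities and moves them by at most $\delta$. This proves the first assertion.

The true and decoupled pseudo-trajectories agree unless, in the decoupled one, two particles touch at a meeting between different clusters. Suppose that the two rays are horizontal; the vertical case is the same. Contact requires the difference of their vertical coordinates to lie in $\overline{S_2}$.

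By Lemma 8.1(iii), the path between the two rays contains two loss edges. Let $b,b'$ be the transverse coordinates of the corresponding impact points. They are independent and uniform on $S_2$.

In the decoupled pseudo-trajectory, changing the impact point of a loss edge translates rigidly all clusters beyond that edge, and changes nothing else. Exactly one of our two particles lies beyond each of the two edges. So their vertical difference is $c\pm b\pm b'$, where $c$ depends only on the other impact points.

By (2.3), contact has probability at most $\mathcal E_N^{1/2}$. There are at most $s+2n$ rays, and a union bound finishes the proof. ∎

## 9. Convergence proof

*Proof of Theorem 3.2(i).* Fix a diagram and parameters as in Lemma 8.1. When the true and decoupled pseudo-trajectories agree, Lemma 7.1 and the continuity of $f_0$ show that the integrand of (7.2) tends to that of the limit series. The convergence is uniform in the impact points.

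By Proposition 8.2 and dominated convergence, the $L^1$ distance between the $n$-th terms of the two series has upper limit at most

$$C_{s,f_0}(s+2n)^2\,2^{-n}\limsup_N\mathcal E_N^{1/2}.$$

The bound (7.3) allows us to sum over $n$. ∎

*Proof of Theorem 3.2(ii).* Take $s=1$, fix the velocity $e_1$, and integrate over the position. Write $g=f_{0,e_1}=f_{0,-e_1}$.

By (7.3), the terms with $n\ge4$ contribute $O(t^4)$ to both series, uniformly in $N$. A head-on meeting requires three adjunctions. So by the proof of Proposition 8.2, the terms with $n\le2$ converge to their limits. For $n=3$, only parameters with a head-on meeting can contribute to the difference. The path of such a meeting uses all three adjunctions, and there are two cases.

*Case 1: one sibling edge and two loss edges.* The head-on gain acts on the initial ray, so the four rays of the path are vertical. If the two end particles collide, they leave the common line of these rays, and the two middle particles remain vertical. So $Z(0)$ contains a vertical velocity whether or not they collide. Since $f_{0,\pm e_2}=0$, the contribution to both series is zero.

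*Case 2: three loss edges.* The four rays are horizontal, and the diagram has weight $-1$. The vertical distance between the two end particles is $\pm b_1\pm b_2\pm b_3$, with $b_i$ independent and uniform on $S_2$. So they collide with probability exactly $\mathcal E_{2,N}$. If they collide, their velocities become vertical and the integrand vanishes. If they do not, the integrand tends to its limit.

The difference of the terms with $n=3$ is therefore $\mathcal E_{2,N}J(t)+o(1)$. Here $J(t)$ is the integral of the product of the four values of $g$, over those diagrams and parameters of Case 2 for which the meeting occurs.

To bound $J(t)$ from below, consider the diagram in which the first two losses act on the initial ray and the third acts on the first new ray. By (8.1), the meeting time is $\sigma_2-\sigma_1+\sigma_3$. It lies in $(\sigma_3,t)$ whenever $\sigma_1<\sigma_2<\sigma_3<t/2$. Hence

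$$\liminf_{t\to0}t^{-3}J(t)\ge\frac1{48}\int g^4\,dx>0.$$

This proves (ii).

If $\mathcal E_N\to0$, part (i) gives convergence. Otherwise one of the two energies is bounded below along a subsequence. Part (ii) then shows that convergence fails at all sufficiently small positive times. ∎

*Proof of Corollary 3.3.* Write each $b_i$ as the coordinate of a uniform point $p_i\in P$ plus a uniform variable in $(-\varepsilon,\varepsilon)$. With probability $1/q$ we have $p_2=-p_1$. Independently, the sum of the three small variables lies in $(-\varepsilon,\varepsilon)$ with probability $2/3$. So $\mathcal E_N\ge2/(3q)$, and convergence fails for bounded $q$.

For the molecule,

$$P=\{5\varepsilon(5^i-5^j)(1,2):1\le i,j\le m\},\qquad q=m^2-m+1.$$

Each functional in (2.2) maps $P$ injectively into $5\varepsilon\mathbb Z$, so (2.2) holds. Also $\delta=O(5^m/N)\to0$.

If $b_1+b_2+b_3$ lies in a shadow, then some $p_4\in P$ makes the corresponding coordinate of $p_1+p_2+p_3+p_4$ smaller than $4\varepsilon$ in absolute value. This forces $p_1+p_2+p_3+p_4=0$. A sum of four powers of $5$ determines its terms up to order, so this equation has at most $24m^4$ solutions. Hence $\mathcal E_N\le24m^4/q^3\to0$, and Theorem 3.2 applies. ∎
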